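# Sparse matrix factorization beyond the square-root barrier

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sparse factor models are interpreted one rank-one contribution at a time, so it matters how many contributions can be computed from the data. With $n$ rows, principal components and rotation methods both stop at about $n^{1/2}$ factors. We show that the limit is $n^{3/4}$ when the factor scales are drawn from a bounded density on a compact interval. More generally, it is $n^{1/2+1/s}$ for factors whose first non-Gaussian cumulant has order $s$. Below this threshold, a polynomial-time algorithm recovers the number of factors and every contribution, under noise as strong as the signal. Above it, detecting a single non-Gaussian factor is at least as hard as the planted vector problem in its conjectured hard regime. We also prove that low-degree polynomials of the data already fail at $n^{2/s}$ factors, so they predict the wrong threshold.

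*Keywords:* computational thresholds, independent component analysis, infinite factor models, low-degree polynomials, planted vector, spike-and-slab priors.

## 1 Introduction

Matrix factorization represents an $n\times p$ data matrix as a sum of $k$ rank-one contributions plus noise. Prediction needs only the sum, whereas interpretation needs the individual terms. Bayesian factor models encourage interpretable terms by combining sparse priors on the factors with a random scale for each contribution (Bhattacharya and Dunson, 2011; Legramanti et al., 2020). Schiavon et al. (2022) use Bernoulli–Gaussian factors with identically distributed scales, and estimate the contributions sequentially. In their experiments, the advantage over competing methods disappears as $k$ grows. We ask how large $k$ can be before no efficient method can separate the contributions.

Two classical arguments suggest the answer $n^{1/2}$. Principal components need the gaps between scales, of order $1/k$, to exceed the sampling error $n^{-1/2}$. Rotation methods and independent component analysis (ICA) use non-Gaussianity instead (Rohe and Zeng, 2023; Bing et al., 2023). For these, $n\gtrsim k^2$ observations suffice in polynomial time, and low-degree polynomials fail with fewer, up to logarithms (Hopkins et al., 2016; Mao and Wein, 2021; Auddy and Yuan, 2023). Auddy and Yuan raise the possibility that structure in the mixing matrix could lower this requirement. Bi et al. (2026) obtain smaller sample sizes from side information, namely several environments with different variances.

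Our main result is that scales and non-Gaussianity together go polynomially further than either does alone, without side information. Heuristically, $d$ factors are mixed by sampling error when their scales lie within $(d/n)^{1/2}$ of each other. An interval of that length contains about $k(d/n)^{1/2}$ scales, so $d\approx k^2/n$. Non-Gaussianity therefore has to resolve a problem of dimension $k^2/n$ rather than $k$. We turn this calculation into an algorithm and into a matching reduction, obtaining the following thresholds for $k$.

| Factor distribution | Equal scales | Continuous scales |
|---|---|---|
| Skewed ($s=3$) | $n^{2/3}$ | $n^{5/6}$ |
| Bernoulli–Gaussian ($s=4$) | $n^{1/2}$ | $n^{3/4}$ |
| General $s\ge3$ | $n^{2/s}$ | $n^{1/2+1/s}$ |

Rotating within groups of close eigenvalues was advocated by Jolliffe (1989) and Szwagier and Pennec (2023). In our setting the spectrum has no usable gaps that could delimit such groups. The spreading of eigenvectors over a spectral window is known for deformed Wigner matrices (Benigni, 2020), and we control it by a relative perturbation argument in the spirit of Jirak and Wahl (2020). We also borrow random tensor contractions from Schramm and Steurer (2017), and recursive splitting of a spectrum from Vempala and Xiao (2015). The nearly linear sample size announced in the latter paper is at odds with the later lower bounds above, and we do not rely on it.

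Section 2 defines the model and states the recovery theorem. Section 3 describes the algorithm. Section 4 gives the lower bounds, and Section 5 discusses what remains open. All proofs are in the Appendix.

## 2 Model and priors

### 2.1 Matrix factorization model

We observe
$$
Y=U\Theta V+E=\sum_{h=1}^k C_h+E,\qquad C_h=\theta_hu_hv_h^\top, \tag{1}
$$
where $U=(u_1,\dots,u_k)$ is $n\times k$, $V=(v_1,\dots,v_k)^\top$ is $k\times p$, and $U,V,E$ are independent. For a fixed constant $K\geq 2$, we assume the following.

- **(A1)** $n/K\le p\le Kn$ and $1/K\le\theta_h\le K$.
- **(A2)** The entries of $U$ are independent, with mean zero, variance one and sub-Gaussian norm at most $K$. They are identically distributed within each $u_h$. Either the same holds for $V$ and the $v_h$, or the $v_h$ are fixed orthogonal vectors of length $p^{1/2}$.
- **(A3)** The rows of $E$ are independent $N_p(0,\Psi)$, with $\|\Psi\|\le Kk$.

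An entry of the signal has variance of order $k$, so (A3) allows a constant signal-to-noise ratio per entry. The rank, the scales, the factor distributions and $\Psi$ are unknown.

Fix an integer $s\ge3$, and let $\kappa_h$ be the $s$-th cumulant of an entry of $u_h$. Without covariates, the factors of Schiavon et al. (2022) are Bernoulli–Gaussian with an inclusion probability $\zeta\in(0,1)$. After standardization they satisfy (A2), with $\kappa_h=3(1-\zeta)/\zeta$ for $s=4$.

### 2.2 Factor scales and recoverable rank

For $\delta\in(0,2/s)$, set $d=n^{2/s-\delta}$. Our only further condition limits how crowded the scales are.

- **(A4)** Every interval of length $(d/n)^{1/2}$ contains at most $Kd$ of the scales $\theta_h$.

Ties are allowed. We count arithmetic operations, and charge $O(n^3)$ for an eigendecomposition.

**Theorem 1.** *Assume (A1)–(A4). The algorithm of Section 3 depends only on $s,\delta,K$, uses $O(n^7)$ operations, and returns rank-one matrices $\hat C_1,\dots,\hat C_{\hat k}$. For each fixed $\varepsilon>0$ and all large $n$, with probability at least $1-1/n$, there are distinct indices $h(1),\dots,h(\hat k)$ such that*
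$$
\|\hat C_j-C_{h(j)}\|_F\le n^{\varepsilon}(k/n)^{1/2}\,\|C_{h(j)}\|_F,\qquad j=1,\dots,\hat k .
$$
*These indices include every $h$ with $|\kappa_h|\ge1/K$, and no $h$ with $\kappa_h=0$.*

Conditions (A1) and (A4) force $k/n$ to be polynomially small, so the error vanishes. If all factors have $|\kappa_h|\geq 1/K$, then $\hat k=k$. For equal scales, (A4) reduces to $k\le Kn^{2/s-\delta}$. A continuous prior on the scales allows many more factors.

**Corollary 1.** *Assume (A1)–(A3), and let the scales be independent draws from a fixed bounded density on $[1/K,K]$. If $k\le n^{1/2+1/s-\delta}$, the conclusion of Theorem 1 holds with probability tending to one.*

The orthogonal case of (A2) covers ICA with an orthogonal mixing matrix, after rescaling the observations and padding them with zeros. With spread-out source variances and kurtoses bounded away from the Gaussian value, $n\ge k^{4/3+\varepsilon}$ observations thus suffice in polynomial time. Up to the factor $n^\varepsilon$, the error matches the minimax rate that Auddy and Yuan (2023) attain efficiently for $n\gtrsim k^2$.

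## 3 Computational strategy

### 3.1 Cumulants within a spectral window

Let $y$ denote a row of $Y/p^{1/2}$, and put $b_h=\theta_hv_h/p^{1/2}$ and $f_h=b_h/|b_h|$. Given $V$, the rows are independent and identically distributed. Their covariance matrix and $s$-th cumulant tensor are
$$
\Sigma=\sum_h b_hb_h^\top+\Psi/p,\qquad T=\sum_h\lambda_hf_h^{\otimes s},\qquad\lambda_h=\kappa_h|b_h|^s .
$$

We estimate $T$ by the formula of Good (1975). Divide a batch of rows into groups $y^{(1)},\dots,y^{(s)}$, and form $X=\sum_{j=1}^se^{2\pi\mathrm ij/s}y^{(j)}$ for each group. Let $\hat T$ be the average of $s^{-1}\operatorname{Re}X^{\otimes s}$ over the groups. This estimator is unbiased and needs no whitening.

We use the same letter for a subspace and its orthogonal projector. Restrict $T$ to a subspace $Q$. In an orthonormal basis of $Q$, write $T_\alpha$ for the symmetric matrix obtained by fixing $s-2$ indices at the multi-index $\alpha$. For a matrix $N$ on $Q$, define
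$$
S(N)=\sum_\alpha T_\alpha NT_\alpha,\qquad \hat S(N)=\sum_\alpha\hat T_\alpha N\hat T'_\alpha , \tag{2}
$$
where $\hat T$ and $\hat T'$ come from disjoint batches. A factor lying almost inside $Q$ is almost an eigenvector of $S(N)$. One application of $\hat S$ is too noisy to reveal this, but a bounded number of independent applications is accurate enough.

### 3.2 Steps of the algorithm

Set
$$
w=n^{1/s-1/2},\qquad\eta=n^{-\delta/25},\qquad L=\lceil100/(3\delta)\rceil .
$$
Each estimate below uses a new batch of rows. Parallel computations, for different subspaces or candidates at the same stage, share their batches. The number of batches is therefore bounded, and each has size proportional to $n$.

1. *Spectral windows.* Compute a sample covariance $\hat\Sigma$. For $j=0,\dots,\lceil K^2/w\rceil$, let $Q$ be its spectral subspace for the interval $[(j-1)w,(j+2)w]$.

2. *Recursive splitting.* For each $Q$, grow a tree of depth $L$ with root $Q$. At a node $P$, draw $G=PG'P$, where $G'$ has independent standard Gaussian entries. Compute
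$$N=\hat S_L\circ\dots\circ\hat S_1(G),\qquad M=(N+N^\top)/2 .$$
The children of $P$ are the spectral subspaces of $M$, as an operator on $Q$, for the intervals $[(j-1)\eta,(j+2)\eta]$ with integers $|j|\le\eta^{-2}$. Each one-dimensional node at depth $L$ supplies a candidate unit vector. Repeat this step $25L$ times independently.

3. *Screening.* For each candidate $x$, compute
$$\hat\gamma=\langle\hat T,x^{\otimes s}\rangle,\qquad\hat\beta=\big\langle\hat T(x^{\otimes(s-2)},\cdot,\cdot),\,\hat T'(x^{\otimes(s-2)},\cdot,\cdot)\big\rangle .$$
Keep $x$ if $|\hat\gamma|\ge1/\log n$ and $\hat\gamma^2\ge(1-\eta)\hat\beta$.

4. *Refinement.* Replace $x$ by the normalization of $\hat T(x^{\otimes(s-1)},\cdot)$. Do this $L$ times.

5. *Sequential inclusion.* Scan the refined candidates. Add the contribution $Yxx^\top$ whenever $|x^\top x'|\le1/2$ for every previously included $x'$. Stop when the list ends or $p$ contributions have been added.

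## 4 Computational limits

### 4.1 Optimality of the exponent

Fix a sub-Gaussian law $\nu$ whose first $s-1$ moments are those of $N(0,1)$ and whose $s$-th cumulant is nonzero. Consider (1) with $p\asymp n$, $k\le n$, standard Gaussian $V$, and $\Psi=\sigma^2I$. Draw the scales independently from a fixed, efficiently computable density $\pi$. We assume that $\pi$ is supported on a compact subinterval of $(0,\infty)$, where it is bounded above and below by positive constants.

Let $\mathbb P_0$ be the law of $Y$ when $U$ is standard Gaussian. Let $\mathbb P_1$ be its law when the entries of $u_1$ are instead drawn from $\nu$. For $k\le n^{1/2+1/s-\delta}$ and $\sigma^2=O(k)$, Corollary 1 gives a consistent test, since $\hat k=0$ under $\mathbb P_0$ and $\hat k=1$ under $\mathbb P_1$.

We compare this with the *planted vector problem* in dimension $d$. Under $\mathbb Q_0$, one observes an $n\times d$ standard Gaussian matrix. Under $\mathbb Q_1$, its first column is replaced by independent draws from $\nu$, and the matrix is then multiplied on the right by an unobserved Haar orthogonal matrix.

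**Theorem 2.** *Fix $\delta>0$, and let $1\le d\le k^2/n^{1+\delta}$. There is a randomized polynomial-time map that takes $\mathbb Q_i$ to within total variation distance $o(1)$ of $\mathbb P_i$, for both $i=0$ and $i=1$.*

*In particular, a consistent polynomial-time test of $\mathbb P_0$ against $\mathbb P_1$ with $k\ge n^{1/2+1/s+\delta}$ yields one for the planted vector problem with $d=\lfloor n^{2/s+\delta}\rfloor$.*

For Bernoulli–Gaussian $\nu$, the planted vector problem is believed to be hard when $d\ge n^{1/2+\delta}$ (Mao and Wein, 2021). Under that conjecture, no polynomial-time algorithm can improve the exponent $3/4$ in Corollary 1. Dudeja and Hsu (2024) give the corresponding evidence for general $s$. The conjecture excludes lattice-valued $\nu$, for which special algorithms exist (Zadik et al., 2022). The reduction itself is unconditional.

### 4.2 Low-degree polynomials

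A common way to predict such thresholds is to ask when polynomials of low degree in the data separate the two hypotheses (Kunisky et al., 2022). Here this gives the wrong answer.

**Theorem 3.** *Fix $\delta>0$, and let $k\ge n^{2/s+\delta}$. Uniformly over polynomials $\psi$ of degree at most $n^{\delta/4}$ in the entries of $Y$,*
$$
|\mathbb E_1\psi-\mathbb E_0\psi|\le o(1)\,(\operatorname{Var}_0\psi)^{1/2}.
$$

For $n^{2/s+\delta}\le k\le n^{1/2+1/s-\delta}$, these polynomials fail while our algorithm succeeds, even with Gaussian noise as strong as the signal. The reason is that a polynomial of degree $J$ sees only $2J$ moments of $\pi$, so it cannot tell continuous scales from heavily tied ones.

Other failures of the low-degree heuristic appear in Buhai et al. (2025), Jia and Vijayaraghavan (2026), and Chen and Li (2026). Our null distribution is not a product measure, so Theorem 3 does not address conjectures restricted to product nulls.

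## 5 Discussion

Heterogeneous scales raise the number of efficiently recoverable sparse contributions from $n^{1/2}$ to $n^{3/4}$. Whitening all retained components before rotating them discards the information responsible for this gain.

The results determine exponents, and several questions remain open. Our algorithm is designed for analysis, and we do not know whether coordinate ascent on the posterior, as in Schiavon et al. (2022), reaches the same threshold. The hard instances of Theorem 2 contain Gaussian nuisance factors. They belong to the class covered by Corollary 1, but we have no lower bound for the subclass in which every factor is sparse. Finally, we assumed a bounded range of scales and did not use covariates, which may move the threshold further.

## Appendix

Constants $c,C$ may depend on $s,\delta,K,\nu,\pi$ and on a fixed moment order $q\ge2$. An event holds with overwhelming probability (w.o.p.) if it fails with probability $O(n^{-A})$ for every $A$. We write $X\prec x$ if $|X|\le n^\varepsilon x$ w.o.p. for every $\varepsilon>0$. Bounds $\|X\|_q\le C_qx$ on all $L^q$ norms imply $X\prec x$. Such statements survive a union bound over polynomially many events.

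For vectors, matrices and tensors, $O(\cdot)$ refers to the Euclidean or Frobenius norm. We often use Minkowski's inequality in the form
$$
\Big\|\Big(\sum_j|X_j|^2\Big)^{1/2}\Big\|_q^2\le\sum_j\|X_j\|_q^2 . \tag{3}
$$

### Proof of Theorem 1

We use the covariance bound of Koltchinskii and Lounici (2017, Theorem 9). Suppose $m$ independent, identically distributed, centered vectors have covariance $A$, and the sub-Gaussian norm of each linear functional is at most a constant times its standard deviation. Then, for $x\ge1$, with probability at least $1-e^{-x}$,
$$
\|\hat A-A\|\le C\{(\|A\|\vartheta/m)^{1/2}+\vartheta/m\},\qquad\vartheta=\operatorname{tr}A+x\|A\| . \tag{4}
$$
We always take $x=\log^2n$.

Put
$$
\tau_h=\theta_h^2,\qquad\Gamma=(d/n)^{1/2}=wn^{-\delta/2},\qquad D=n^{2/s-\delta/3},
$$
and let $B=(b_1,\dots,b_k)$ and $F=(f_1,\dots,f_k)$. By (A1) and (A4), $k\le Cd/\Gamma=Cn\Gamma$. Applying (4) to the columns of $V$ gives $\|F^\top F-I\|\prec(k/n)^{1/2}$. Moreover, w.o.p.,
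$$
\|F^\top F-I\|\le\eta^5,\qquad|b_h|\asymp1,\qquad\|\Sigma\|\le C,\qquad\operatorname{tr}\Sigma\le Ck . \tag{5}
$$
Since $s\ge3$ and $\delta<2/3$, for large $n$ we also have
$$
(D/n)^{1/2}+D^{s/2}/n\le\eta^5 . \tag{6}
$$

**Lemma 1.** *W.o.p., for every $h$, some subspace $Q$ of Step 1 satisfies $\dim Q\le D$ and $|f_h-Qf_h|\le\eta^5$.*

*Proof.* Let $z=\tau_h+\mathrm iw$. For a symmetric matrix $A$, let $\mathcal K(A)$ be the sum of the $k$ largest singular values of $(A-z)^{-1}$.

Put $R=|A-z|^{-1/2}$, and suppose that $\Delta=R(A'-A)R$ has norm $e\le1/2$. The matrix $W=R(A-z)R$ is unitary, and $(A'-z)^{-1}=R(W+\Delta)^{-1}R$. Using $\|R\|^2\le1/w$ and Horn's inequality for singular values of products, we get
$$
w\|(A'-z)^{-1}-(A-z)^{-1}\|\le2e,\qquad\mathcal K(A')\le2\mathcal K(A). \tag{7}
$$

By (A4),
$$\mathcal K(\Theta^2)\le C\sum_{0\le j\le C/\Gamma}\frac{d}{w+j\Gamma}\le Cn\Gamma\log n .$$
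We apply (7) to three pairs $(A,A')$, each time with $e\le e_0=Cn^{-\delta/4}\log^2n$.

* *The pair $(\Theta^2,B^\top B)$.* Here $A'$ is a sample covariance of $p$ vectors with covariance $A$. The matrix $RAR$ has norm at most $C/w\le Cn\Gamma$ and trace at most $Cn\Gamma\log n$. So (4) gives $e\le C\{(\Gamma/w)^{1/2}\log n+\Gamma\log^2n\}\le e_0$.
* *The pair $(BB^\top,\Sigma)$.* We have $\mathcal K(BB^\top)\le\mathcal K(B^\top B)+Ck$. Also $e\le\|\Psi\|/(pw)\le C\Gamma/w$.
* *The pair $(\Sigma,\hat\Sigma)$.* All but $k$ eigenvalues of $\Sigma$ are at most $\|\Psi\|/p=o(1)$. Hence $\operatorname{tr}(R\Sigma R)\le C\mathcal K(\Sigma)+C\|\Psi\|\le Cn\Gamma\log n$. Given $V$, (4) applies as in the first case.

The matrix $w(\Theta^2-z)^{-1}-\mathrm i$ annihilates the $h$-th coordinate vector. Combining (7) for the three pairs with the identity $(BB^\top-z)^{-1}B=B(B^\top B-z)^{-1}$ gives
$$
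|\{w(\hat\Sigma-z)^{-1}-\mathrm i\}f_h|\le Ce_0 .
$$
For real $x$ with $|x-\tau_h|\ge w$, we have $|w/(x-z)-\mathrm i|=|x-\tau_h|/|x-z|\ge2^{-1/2}$. The window with $j=\lfloor\tau_h/w\rfloor$ therefore satisfies $|f_h-Qf_h|\le Ce_0\le\eta^5$.

On the orthogonal complement of the range of $B$, the quadratic form of $\hat\Sigma$ involves only noise, and is $o(1)$ by (4). Thus $\dim Q\le k$. Every eigenvalue in the window is within $2w$ of $\tau_h$, so
$$\dim Q\le Cw\mathcal K(\hat\Sigma)\le Cn^{2/s-\delta/2}\log n\le D .\qquad\square$$

From now on we condition on $V$ satisfying (5).

**Lemma 2.** *For every fixed tensor $A$ of order $s$,*
$$
\|\langle\hat T-T,A\rangle\|_q\le Cn^{-1/2}\|(\Sigma^{1/2})^{\otimes s}A\|_F\le Cn^{-1/2}\|A\|_F .
$$

*Proof.* Write $y=\Lambda\xi$, where $\Lambda\Lambda^\top=\Sigma$ and $\xi$ consists of a row of $U$ and independent standard Gaussians. Then $X=\Lambda Z$, where $Z$ has independent complex coordinates with bounded moments.

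The $r$-th cumulant of $Z_l$ is that of $\xi_l$ multiplied by $\sum_je^{2\pi\mathrm ijr/s}$. Hence $\mathbb EZ_l^r=0$ for $1\le r<s$, and $\mathbb EZ_l^s$ is $s$ times the $s$-th cumulant of $\xi_l$. This shows that $\mathbb EX^{\otimes s}=sT$.

Next, $\langle X^{\otimes s},A\rangle=\langle Z^{\otimes s},A'\rangle$ with $\|A'\|_F=\|(\Sigma^{1/2})^{\otimes s}A\|_F$. Group the terms by the order and multiplicities of their indices. After centering, we obtain a bounded number of sums
$$
\sum_{l_1<\dots<l_r}a_{l_1\dots l_r}\prod_{j=1}^r\big(Z_{l_j}^{m_j}-\mathbb EZ_{l_j}^{m_j}\big),\qquad\sum a_{l_1\dots l_r}^2\le C\|A'\|_F^2 .
$$
Here we used that all $m_j<s$ when $r\geq2$. For martingale differences $d_l$, Burkholder's inequality and (3) give $\|\sum d_l\|_q^2\le C\sum\|d_l\|_q^2$. Applying this successively to $l_r,\dots,l_1$ bounds each sum by $C\|A'\|_F$ in $L^q$. Applying it once more to the average over groups gives the factor $n^{-1/2}$. $\square$

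Recall Schur's inequality for entrywise products: $\|A\circ A'\|\le\max_iA_{ii}\,\|A'\|$ when $A$ is positive semidefinite. With (5), it shows that the Gram matrix of the vectors $(Qf_l)^{\otimes j}$ has norm at most $2$, for any subspace $Q$ and any $j\ge1$. So every matrix unfolding of the restriction of $T$ to $Q$ has norm at most $C$. For matrices $H,H_\alpha$ and vectors $x_\alpha$, this gives
$$
\begin{gathered}
\sum_\alpha\|T_\alpha H\|_F^2\le C\|H\|_F^2,\qquad
\Big\|\sum_\alpha T_\alpha H_\alpha\Big\|_F^2\le C\sum_\alpha\|H_\alpha\|_F^2,\\
\Big\|\sum_\alpha x_\alpha\otimes T_\alpha\Big\|_F^2\le C\sum_\alpha|x_\alpha|^2 .
\end{gathered}\tag{8}
$$
In particular, for a unit vector $x$ and an orthonormal basis $(e_j)$ of $Q$,
$$
\sum_j\|S(xe_j^\top)\|_F^2=\Big\|\sum_\alpha(T_\alpha x)\otimes T_\alpha\Big\|_F^2\le C . \tag{9}
$$

Fix $Q$ with $\dim Q\le D$. We measure a random matrix $N$ on $Q$ in three ways:
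$$
\begin{gathered}
\phi(N)=\big\|\|N\|_F\big\|_q,\qquad
\iota(N)=\sup_{\|H\|_F=1}\|\langle N,H\rangle\|_q,\\
\rho(N)=\sup_{|x|=1}\max\big\{\||Nx|\|_q,\ \||N^\top x|\|_q\big\}.
\end{gathered}
$$
The suprema are over deterministic $H$ and $x$. By (3), we have $\phi\le D^{1/2}\rho$ and $\rho\le D^{1/2}\iota$. Likewise, $\|\|NH\|_F\|_q\le\rho(N)\|H\|_F$ for any deterministic rectangular $H$.

**Lemma 3.** *Let $N$ be independent of the batches in $\hat S$, and put $\Xi=(\hat S-S)N$. Then:*

*(i) $\phi(SN)\le C\phi(N)$, $\iota(SN)\le C\iota(N)$ and $\rho(SN)\le C\iota(N)$.*

*(ii) $\phi(\Xi)\le C\eta^5\phi(N)$ and $D^{1/2}\iota(\Xi)\le C\eta^5\rho(N)$.*

*(iii) If $G$ is drawn as in Step 2 on a fixed subspace $P\subset Q$ of dimension $r$, and $N_j=\hat S_j\circ\dots\circ\hat S_1(G)$, then*
$$\rho(N_L-S^LG)\le C\eta^5,\qquad\phi(N_L)\le Cr^{1/2}.$$

*Proof.* (i) By (8), $S$ is bounded for the Frobenius norm. It is also self-adjoint and commutes with transposition. This gives the first two bounds. The coordinates of $(SN)^\top x$ are $\langle N,S(xe_j^\top)\rangle$, so (3) and (9) give the third.

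(ii) With $\Delta=\hat T-T$ and $\Delta'=\hat T'-T$,
$$
\Xi=\sum_\alpha\Delta_\alpha NT_\alpha+\sum_\alpha T_\alpha N\Delta'_\alpha+\sum_\alpha\Delta_\alpha N\Delta'_\alpha .
$$
Take the inner product with a deterministic $H$, and condition on $N$. By Lemma 2, the first term has $L^q$ norm at most
$$Cn^{-1/2}\Big(\sum_\alpha\|NT_\alpha H^\top\|_F^2\Big)^{1/2}.$$
Integrating over $N$ and using (8) bounds its contribution to $\iota$ by $Cn^{-1/2}\rho(N)$. Summing squares over $H=e_ie_j^\top$ instead bounds its contribution to $\phi$ by $C(D/n)^{1/2}\phi(N)$. The second term is handled by transposition.

For the third term, apply Lemma 2 to $\Delta$, and then to each entry of each $H\Delta'_\alpha N^\top$. There are at most $D^{s-2}$ values of $\alpha$, so the conditional $L^q$ norm is at most $Cn^{-1}D^{(s-2)/2}\|H\|_F\|N\|_F$. Its contributions to $\iota$ and $\phi$ are thus at most $Cn^{-1}D^{(s-1)/2}\rho(N)$ and $Cn^{-1}D^{s/2}\phi(N)$. Now use (6).

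(iii) We have $\iota(G)\le C$, $\rho(G)\le Cr^{1/2}$ and $\phi(G)\le Cr$. For $1\le j\le L$, part (i) gives $\rho(S^jG)\le C$. Also $\mathbb E\|SG\|_F^2\le Cr$ by (9), and $SG$ is Gaussian, so $\phi(S^jG)\le Cr^{1/2}$.

Put $N_0=G$ and $\Xi_i=(\hat S_i-S)N_{i-1}$, so that
$$N_j=S^jG+\sum_{i<j}S^{j-i}\Xi_i+\Xi_j .$$
By (i) and (ii), for $i<j$,
$$
\rho(S^{j-i}\Xi_i)\le C\eta^5D^{-1/2}\rho(N_{i-1}),\qquad\rho(\Xi_j)\le C\eta^5\rho(N_{j-1}).
$$
Induction first gives $\rho(N_j)\le Cr^{1/2}$. Hence $\rho(S^{j-i}\Xi_i)\le C\eta^5(r/D)^{1/2}$ for $i<j$, and
$$
\rho(N_j-S^jG)\le C\eta^5\{1+\rho(N_{j-1})\},\qquad\phi(N_j)\le Cr^{1/2}+C\eta^5\phi(N_{j-1}).
$$
Iterating yields $\rho(N_j)\le C(1+\eta^{5j}r^{1/2})$ and $\phi(N_j)\le C(r^{1/2}+\eta^{5j}r)$. Since $\eta^{5(L-1)}\le1/n$, both claims follow. $\square$

Fix $h$ with $|\kappa_h|\ge1/K$, and condition on a window $Q$ given by Lemma 1. Put $a=Qf_h/|Qf_h|$ and $\lambda=\lambda_h$, so that $|\lambda|\asymp1$.

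**Lemma 4.** *Let $P$ be a node of dimension $r$ with $|a-Pa|\le\eta^3$. Given the earlier stages, with probability at least $1-C\eta^{1/10}$, some child $P'$ satisfies*
$$|a-P'a|\le\eta^3,\qquad\dim P'\le1+\eta^{1/2}r .$$

*Proof.* By (5) and Lemma 1, $F^\top a$ is within $C\eta^5$ of the $h$-th coordinate vector. So, on $Q$, we have $T(a,\cdot)=\lambda a^{\otimes(s-1)}+O(\eta^5)$. Writing $a^\alpha$ for the coordinates of $a^{\otimes(s-2)}$, we obtain
$$
T_\alpha a=\lambda a^\alpha a+x_\alpha,\qquad\sum_\alpha|x_\alpha|^2\le C\eta^{10},\qquad\sum_\alpha a^\alpha T_\alpha=\lambda aa^\top+O(\eta^5).
$$
It follows that $S(aa^\top)=\lambda^2aa^\top+O(\eta^5)$. Moreover, for any $N$,
$$
(SN)a=\lambda\Big(\sum_\alpha a^\alpha T_\alpha\Big)Na+\sum_\alpha T_\alpha Nx_\alpha .
$$
By (8), the component of this vector orthogonal to $a$ has $L^q$ norm at most $C\eta^5\rho(N)$. Apply this to $N=S^{L-1}G$ and its transpose, and use Lemma 3(iii). With $\mu=a^\top Ma$, we get $|Ma-\mu a|\prec\eta^5$ and $|\mu|\prec1$.

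W.o.p., the child $P'$ with $j=\lfloor\mu/\eta\rfloor$ therefore exists. Its interval contains $[\mu-\eta,\mu+\eta]$, so
$$|a-P'a|\le|Ma-\mu a|/\eta\le\eta^3 .$$

It remains to bound its dimension. Let $\bar a=Pa/|Pa|$ and $g=\bar a^\top G\bar a$. Then $g$ is standard Gaussian and independent of $G-g\bar a\bar a^\top$. By linearity, $M=M_0+gM_1$, where $M_0$ is independent of $g$, and $M_1$ is the matrix that Step 2 produces from $\bar a\bar a^\top$ in place of $G$.

The Frobenius bounds of Lemma 3, with $|\bar a-a|\le2\eta^3$, give $\|M_1-\lambda^{2L}aa^\top\|_F\prec\eta^3$ and $\|M_0\|_F\prec r^{1/2}$. Thus, w.o.p.,
$$
\|M-M_0-g\lambda^{2L}aa^\top\|\le\eta^2,\qquad\|M_0\|_F^2\le r\eta^{-1/10}.
$$
Put $\mu'=a^\top M_0a+g\lambda^{2L}$, and let $m$ be the number of eigenvalues of $M_0$ within $3\eta$ of $\mu'$. Weyl's inequality and rank-one interlacing give $\dim P'\le1+m$.

Given $M_0$, the variable $\mu'$ has density at most $C$. So $|\mu'|>2\eta^{1/10}$, except with probability $C\eta^{1/10}$. On that event, only eigenvalues of modulus at least $\eta^{1/10}$ can count towards $m$. There are at most $r\eta^{-3/10}$ of these, and each counts with probability at most $C\eta$. By Markov's inequality, their count exceeds $r\eta^{1/2}$ with probability at most $C\eta^{1/5}$. $\square$

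We can now complete the proof of the theorem.

*Candidates.* Apply Lemma 4 at $L$ successive levels. With probability at least $1-C\eta^{1/10}$, some node $P$ at depth $L$ satisfies $|a-Pa|\le\eta^3$ and
$$\dim P\le(1-\eta^{1/2})^{-1}+\eta^{L/2}D<2,$$
because $\eta^{L/2}\le n^{-2/3}$. This node supplies a candidate within $C\eta^3$ of $\pm f_h$. All $25L$ repetitions fail with probability $O(n^{-3})$, so we may take a union bound over $h$.

*Screening.* For any candidate $x$, put $c_l=f_l^\top x$. The population versions of $\hat\gamma$ and $\hat\beta$ are
$$
\gamma=\sum_l\lambda_lc_l^s,\qquad
\beta=\Big\|\sum_l\lambda_lc_l^{s-2}f_lf_l^\top\Big\|_F^2=\{1+O(\eta^5)\}\sum_l\lambda_l^2c_l^{2s-4}.
$$
The last equality uses (5) and Schur's inequality. Lemma 2 bounds $\hat\gamma-\gamma$ and the two linear error terms in $\hat\beta-\beta$ by $Cn^{-1/2}$ in $L^q$. Applied twice in its weighted form, it bounds the product of the two errors by $Cn^{-1}\operatorname{tr}\Sigma^2\le Ck/n$. So both estimation errors are at most $\eta^4$ w.o.p., for all candidates.

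A candidate within $C\eta^3$ of $\pm f_h$, with $|\kappa_h|\geq 1/K$, has $\gamma^2=\lambda_h^2+O(\eta^3)$ and $\beta=\lambda_h^2+O(\eta^3)$. It is therefore kept.

Conversely, any retained candidate has $\gamma\ne0$ and $\sum_l\lambda_l^2c_l^{2s-4}\le(1+3\eta)\gamma^2$. By Cauchy–Schwarz,
$$\gamma^2\le\Big(\sum_l\lambda_l^2c_l^{2s-4}\Big)\Big(\sum_lc_l^4\Big),$$
so $\sum_lc_l^4\ge1-3\eta$. Since $\sum_lc_l^2\le1+\eta^5$, some $l$ has $c_l^2\ge1-4\eta$. Thus $x$ is within $3\eta^{1/2}$ of $\pm f_l$. Also $|\lambda_l|\ge|\gamma|-C\eta^{1/2}\ge1/(2\log n)$, and in particular $\kappa_l\ne0$.

*Refinement.* Let $e$ be the distance from $x$ to $\pm f_l$. Then $\sum_{j\ne l}c_j^2\prec e^2+k/n$, and
$$T(x^{\otimes(s-1)},\cdot)=\lambda_lc_l^{s-1}f_l+O\Big(\sum_{j\ne l}c_j^2\Big).$$
By Lemma 2 and (3), the sampling error has norm $\prec(\operatorname{tr}\Sigma/n)^{1/2}\le C(k/n)^{1/2}$. The new distance is therefore $\prec e^2+(k/n)^{1/2}$. After $L$ iterations it is $\prec(k/n)^{1/2}$.

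*Inclusion.* Refined candidates near the same $\pm f_l$ have absolute inner product $1-o(1)$. Those near different factors have inner product $o(1)$. Step 5 thus includes exactly one candidate for each factor represented.

W.o.p., $\|U\|\le Cn^{1/2}$, $\|E\|\le C(kn)^{1/2}$, $\|Y\|\le Cn$ and $\|C_l\|_F\asymp n$. Hence
$$
\|Yxx^\top-C_l\|_F\le\|Y\|\,\|xx^\top-f_lf_l^\top\|_F+Cn\|F^\top F-I\|+\|E\|\prec(kn)^{1/2},
$$
which is the stated error bound.

*Cost.* There are $O(n^{1/2})$ trees, each with $O(\eta^{-2L})=O(n^3)$ nodes. List the projected vectors $QX$ of a batch together with their complex conjugates as $X_i$. Then $\hat S(N)$ is a multiple of
$$\sum_{i,j}(X_i^\top X'_j)^{s-2}(X_i^\top NX'_j)\,X_iX_j'^\top ,$$
which matrix multiplication evaluates in $O(n^3)$ operations. Each node and each candidate therefore costs $O(n^3)$, and the total is $O(n^7)$. $\blacksquare$

### Proof of Corollary 1

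Partition $[1/K,K]$ into intervals of length at most $\Gamma=(d/n)^{1/2}$, all but one of length exactly $\Gamma$. The number of scales in each is binomial, with mean at most $Ck\Gamma\le Cdn^{-\delta/2}$. By Chernoff's inequality, w.o.p. every count is at most $d/3$. Any interval of length $\Gamma$ meets at most three cells, so (A4) holds. Apply Theorem 1 conditionally on the scales. $\blacksquare$

### Proof of Theorem 2

We show that a block of tied Gaussian factors hides small changes in nearby scales. This lets us move those scales onto the block, and then repeat with the larger block. The first step combines the likelihood ratio of a weak spike (Onatski et al., 2013) with moment matching for mixtures (see Wu and Yang, 2020).

**Lemma 5.** *Let $1\le m\le p$, and let $g_1,\dots,g_m$ be independent $N_p(0,I)$. Write $\mu_x$ for the law of*
$$(1+x)g_1g_1^\top+\sum_{l=2}^mg_lg_l^\top .$$
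*Let $\epsilon\le1/2$ and $\ell=\epsilon(m/p)^{1/2}$. If probability measures $H,H'$ on $[-\ell,\ell]$ have the same first $r$ moments, then*
$$
d_{\rm TV}\Big(\int\mu_x\,dH,\int\mu_x\,dH'\Big)\le2\epsilon^{r+1}.
$$

*Proof.* Draw $\omega$ uniformly from the unit sphere of $\mathbb R^m$. Given $\omega$, let $W$ have $p$ independent $N_m(0,I+x\omega\omega^\top)$ rows. Then $WW^\top\sim\mu_x$, so it suffices to compare the laws of $W$.

Let $\mathcal L_x$ be the likelihood ratio of $W$ with respect to $x=0$. For an independent copy $\omega'$ of $\omega$, a Gaussian integral gives
$$
\mathbb E_0\mathcal L_x\mathcal L_{x'}=\mathbb E\big(1-xx'\langle\omega,\omega'\rangle^2\big)^{-p/2}=\sum_{j\ge0}c_j(xx')^j .
$$
In terms of rising factorials,
$$c_j=\frac{(p/2)_j}{j!}\,\frac{(1/2)_j}{(m/2)_j}\le(p/m)^j .$$
Therefore
$$
\mathbb E_0\Big\{\int\mathcal L_x\,d(H-H')\Big\}^2=\sum_{j>r}c_j\Big\{\int x^j\,d(H-H')\Big\}^2\le4\sum_{j>r}\epsilon^{2j}.
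$$
The Cauchy–Schwarz inequality completes the proof. $\square$

Set $\epsilon=n^{-\delta/4}$ and $r=\lceil8/\delta\rceil$, and define
$$
m_j=\min\{d,\lceil n^{j\delta/8}\rceil\},\qquad\ell_j=\epsilon(m_{j-1}/p)^{1/2}.
$$
Then $m_0=1$ and $m_r=d\le p$. Condition on $\theta_1$, and divide the factors $2,\dots,k$ into $r$ groups of nearly equal size. Parametrize their scales by $x_h=\theta_h^2/\theta_1^2-1$.

*The modified scales.* Uniformly in $\theta_1$, the density of $x_h$ is at least a constant $c_0>0$ on one of the intervals $[0,\ell_j]$ and $[-\ell_j,0]$. Its law thus contains, with weight $c_0\ell_j$, the uniform distribution $H_j$ on that interval.

In group $j$, replace this mixture component by its Gauss–Lobatto quadrature $H_j'$ with $r+1$ nodes. This is a probability measure on the same interval, with the same first $r$ moments. It gives each endpoint, and hence $0$, a positive mass depending only on $r$.

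After the modification, the number of scales in group $j$ equal to $\theta_1$ is binomial. Since $k\ge d^{1/2}n^{(1+\delta)/2}$, its mean is at least
$$
ck\ell_j\ge cn^{\delta/4}(dm_{j-1})^{1/2}\ge cn^{\delta/8}m_j .
$$
So this number is at least $m_j$ w.o.p.

*The modification is undetectable.* Make the replacements one factor at a time, in the order of the groups. When we modify a factor $h$ in group $j$, w.o.p. the previous group already contains $m_{j-1}-1$ factors of scale $\theta_1$. For $j=1$ none is needed.

Condition on all scales other than $\theta_h$. Apply Lemma 5, with $m=m_{j-1}$, to $v_h$ and the loadings of those tied factors. The remaining terms are independent of them. Hence the law of $A=\sum_{l\ge2}\theta_l^2v_lv_l^\top$ changes by at most $2\epsilon^{r+1}=O(n^{-2})$ in total variation. All the replacements together change it by $o(1)$.

Under either hypothesis, given $A$ and $C_1$, the rows of $\sum_{l\ge2}C_l$ are independent $N_p(0,A)$. So the modified law of $Y$ is within $o(1)$ of $\mathbb P_i$, for $i=0,1$.

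*The reduction.* Let $X\in\mathbb R^{n\times d}$ be an instance of the planted vector problem. Draw $\theta_1$ and the modified scales. W.o.p., we can select a set $I$ of $d$ indices, including $1$, that all have scale $\theta_1$. If not, return the zero matrix.

Draw a $d\times p$ standard Gaussian matrix $V'$, Gaussian contributions $C_h$ for $h\notin I$ with the scales already drawn, and the noise $E$. Return
$$
\theta_1XV'+\sum_{h\notin I}C_h+E .
$$
Under either $\mathbb Q_i$, we may write $X=U'O$, where $O$ is Haar orthogonal and $U'$ has the law of $(u_h)_{h\in I}$ under $\mathbb P_i$. The matrix $OV'$ is standard Gaussian and independent of $U'$. Thus $\theta_1XV'$ has the law of $\sum_{h\in I}C_h$. On the event that $I$ exists, the output has exactly the modified law. $\blacksquare$

### Proof of Theorem 3

Let $J=\lfloor n^{\delta/4}\rfloor$. We first bound polynomials for the planted vector problem, following the calculation of Mao and Wein (2021).

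Let $\nu_i$ be the mean under $\nu$ of the $i$-th orthonormal Hermite polynomial. Then $\nu_0=1$, and $\nu_i=0$ for $0<i<s$. For independent $u\sim\nu$ and $g\sim N(0,1)$, we have $\nu_i=(i!)^{-1/2}\mathbb E(u+\mathrm ig)^i$. Sub-Gaussianity therefore gives $\nu_i^2\le C_0^i$.

Let $a_j$ be the coefficient of $x^j$ in $(\sum_i\nu_i^2x^i)^n$. At $x=n^{-1/s}/C_0$, this series is at most $(1+2/n)^n$. Hence $a_j\le e^2(C_0n^{1/s})^j$.

Given the hidden direction $\omega$, the rows are independent under $\mathbb Q_1$. For one row, the vectors of degree-$i$ Hermite means under directions $\omega$ and $\omega'$ have inner product $\nu_i^2\langle\omega,\omega'\rangle^i$. So the squared means of all orthonormal Hermite polynomials of total degree $j$ sum to $a_j\mathbb E\langle\omega,\omega'\rangle^j\le a_j(j/d)^{j/2}$. By Cauchy–Schwarz, every polynomial $\psi$ of degree at most $J$ satisfies
$$
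|\mathbb E_{\mathbb Q_1}\psi-\mathbb E_{\mathbb Q_0}\psi|^2\le\chi(d)\operatorname{Var}_{\mathbb Q_0}\psi,\qquad
\chi(d)=e^2\sum_{j=1}^J\big\{C_0n^{1/s}(J/d)^{1/2}\big\}^j . \tag{10}
$$

Now let $\psi$ be a polynomial in $Y$ of degree at most $J$. The scales are independent and $Y$ is affine in each of them. Thus $\mathbb E_0\psi$, $\mathbb E_1\psi$ and $\mathbb E_0\psi^2$ depend on $\pi$ only through its first $2J$ moments. We may therefore replace $\pi$ by its Gaussian quadrature with $J+1$ nodes.

The weight of a node is $\int l^2\,d\pi$, where $l$ is its Lagrange polynomial of degree $J$. Expanding in Legendre polynomials shows that $\sup l^2$ is at most $(J+1)^2$ times the average of $l^2$ over the support of $\pi$. Since $\sup l^2\ge1$ and $\pi$ is bounded below, every weight is at least $c/J^2$.

Under the quadrature, let $d$ be the number of scales equal to $\theta_1$. Given the scales, the corresponding contributions sum to $\theta_1XV'$ in law, with $X\sim\mathbb Q_i$ as in the previous proof. Everything other than $X$ has the same law under both hypotheses. Averaging $\psi$ over those variables leaves a polynomial in $X$ of degree at most $J$, and does not increase the variance. Applying (10), and then Cauchy–Schwarz over the scales, gives
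$$
|\mathbb E_1\psi-\mathbb E_0\psi|^2\le\mathbb E\chi(d)\,\operatorname{Var}_0\psi .
$$

By Chernoff's inequality, $d\ge ck/J^2$ except with probability $\exp(-ck/J^2)$. In that case $Jn^{2/s}/d\le CJ^3n^{-\delta}\to0$, so $\chi(d)=o(1)$. In all cases $\chi(d)\le\exp(CJ\log n)$. Since $k/J^3\ge n^{2/s}$, the exceptional event contributes $o(1)$ as well. Hence $\mathbb E\chi(d)\to0$. $\blacksquare$
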